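\documentclass{elsarticle}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\CC{{\mathbb C}}
\def\Ga{{\mathbb G}_a}
\def\Gm{{\mathbb G}_m}
\def\EE{{\mathbf E}}
\def\PP{{\mathbf P}}
\def\E{{\mathcal E}}
\def\R{{\mathcal R}}
\def\m{{\mathfrak m}}
\def\fh{{\mathfrak h}}
\def\ft{{\mathfrak t}}
\def\fq{{\mathfrak q}}
\def\Qbar{\overline{\QQ}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

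\begin{document}

\begin{frontmatter}

\title{The structure of the ring of values of $E$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The values of Siegel's $E$-functions at algebraic points form a subring $\EE$ of the complex numbers. Fischler and Rivoal recently showed that $\EE$ is not a field, and they conjecture that its only units are the numbers $\alpha e^\beta$ with $\alpha\ne0$ and $\beta$ algebraic. We prove this conjecture, and we determine the ring $\EE$ up to isomorphism. It is the tensor product of the group algebra spanned by the numbers $e^\beta$, a polynomial ring in countably many variables, and countably many copies of the coordinate ring of each simply connected almost simple group. It follows that Ritt's factorisation theorem for exponential polynomials has an analogue for values of $E$-functions. The proofs rest on Picard-Vessiot theory over differentially simple rings, which describes these values by a closed fibre of a torsor.
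\end{abstract}

\end{frontmatter}

\section{Introduction}

Siegel introduced $E$-functions in order to extend the Lindemann-Weierstrass theorem from $e^x$ to functions such as the Bessel function $J_0(x)$. Their values at algebraic points form a ring $\EE\subseteq\CC$, which was studied in \cite{FR16}. The algebraic relations among finitely many given elements of $\EE$ are controlled by the theorem of Siegel and Shidlovskii and its refinement by Beukers \cite{Beu}. It is a different matter to decide whether the inverse of an element, or the quotient of two elements, lies in $\EE$ again, because this is a question about all $E$-functions at once.

The basic open problem here is the following conjecture (see \cite[Probl\`eme 6]{Riv} and \cite[Conj.~1.2]{FR26}): \emph{the units of $\EE$ are exactly the numbers $\alpha e^\beta$ with $\alpha,\beta\in\Qbar$, $\alpha\neq0$.} The best result so far is due to Fischler and Rivoal \cite{FR26}. Using asymptotic expansions, they proved that $\EE$ is not a field, and that it is neither Noetherian nor factorial. They verified the conjecture for $\Qbar$-linear combinations of numbers $e^\beta$, and they showed that $J_0(1)$ and certain values of Kummer's function are not units. They also raised the question of factorisation in $\EE$.

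In this article, we approach these questions through Maurischat's Picard-Vessiot theory of differentially simple rings \cite{Mau}. A Picard-Vessiot ring over the field $\Qbar(x)$ cannot be specialised at $x=1$. Over the differentially simple ring $\Qbar[x^a\mid a\in\QQ]$ it can, and the fibre is a torsor under the Galois group. Moreover, differential modules over such a ring are projective, and this implies that the fibres of different Picard-Vessiot rings fit together. Combined with theorems of Andr\'e and Beukers, this turns questions on $\EE$ into questions on linear algebraic groups.

Our first main result is a proof of the conjecture (see Thm.~\ref{thm:units}). The second one is an isomorphism of $\Qbar$-algebras
$$\EE\;\cong\;\Qbar[e^\beta\mid\beta\in\Qbar]\;\otimes\;\Qbar[t_1,t_2,\dots]\;\otimes\;\bigotimes_{j\ge1}\Qbar[H_j],$$
where $H_1,H_2,\dots$ is a list of simply connected almost simple groups in which every type occurs infinitely often (see Thm.~\ref{thm:structure}). We deduce that greatest common divisors exist in $\EE$, and that every non-zero element is a product of a unit, of prime elements and of numbers $e^\beta-\alpha$ (see Cor.~\ref{cor:ritt}). This is a numerical analogue of Ritt's theorem \cite{Ritt}, and of the factorisation of $E$-functions conjectured in \cite{FR25}. All results are unconditional.

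Several ingredients have predecessors. Andr\'e \cite{And14} specialised solution algebras over differentially simple rings to derive Beukers' theorem from that of Siegel and Shidlovskii. The Galois groups below are closely related to the Tannakian category of $E$-operators used by Fres\'an and Jossen \cite{FJ}. The $p$-adic criterion that we need is modelled on the Bombieri-Andr\'e theorem for $G$-operators \cite[Ch.~VII]{DGS} and on the bounds of Christol and Dwork \cite{CD}; for a related characterisation of $E$-operators see \cite{Man}. We prove the version that we use.

\smallskip

Section 2 fixes the notation and states the three theorems on which we build. In Section 3, we compute the fibres at $x=1$ and prove the conjecture on units. The rest of the article is needed for the structure theorem. Section 4 expresses the condition on the denominators of an $E$-function by generic radii of convergence. Section 5 applies this twice: semisimple quotients of our Galois groups lift to their simply connected covers, and every type of simple group occurs. In Section 6, we put these results together.

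\section{Basic notation}

We write $k=\Qbar\subseteq\CC$. Algebraic groups are linear algebraic groups over $k$, semisimple groups are connected, and $k[G]$ is the coordinate ring of $G$. Tensor products without subscript are taken over $k$.

An {\bf $E$-function} is a series $f=\sum_{n\ge0}a_nx^n/n!\in k[[x]]$ which satisfies a non-zero linear differential equation over $k(x)$, and for which there is $c>0$ such that, for all $n$, the conjugates of $a_n$ and the least common denominator of $a_0,\dots,a_n$ have absolute value at most $c^{n+1}$. The coefficients of $f$ lie in a number field. The $E$-functions form a countable $k[x]$-algebra $\E$, which is stable under $d/dx$ and under $f\mapsto (f-f(0))/x$. Since $f(\alpha x)\in\E$ for all $f\in\E$ and $\alpha\in k$, the {\bf ring of values} is
$$\EE=\{f(1)\mid f\in\E\}.$$

Let $\ell$ be a variable, which plays the role of $\log x$, and let
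$$\Omega:=\bigcup_{m\geq1}k((x^{1/m}))(\ell).$$
We equip $\Omega$ with the derivation $\delta=x\,d/dx$, where $\delta\ell=1$. Its field of constants is $k$, and the partial derivative $\partial_\ell$ commutes with $\delta$. We work with the differential subrings
$$S:=k[x^a\mid a\in\QQ]\qquad\text{and}\qquad\R:=S[\E,\ell].$$
The maximal ideal of $S$ generated by all $x^a-1$ is denoted by $\m$. For $z=x^{1/m}$ one has
\begin{equation}\label{eq:Ez}
\E[z,z^{-1}]\cap k[[z]]=\E[z]=\bigoplus_{0\le j<m}z^j\E.
\end{equation}

\begin{thm}[Andr\'e, {\cite[Thm.~4.2 and 4.3]{And00}}]\label{thm:andre}
Every $E$-function is annihilated by a monic operator in $k[x,x^{-1}][\delta]$ which has a full basis of solutions in $\R$.
\end{thm}

Such an operator is obtained from an $E$-operator by dividing by its leading coefficient, which is a monomial in $x$.

\begin{thm}[Beukers, {\cite[Prop.~4.1]{Beu}}]\label{thm:beukers}
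If $f\in\E$ and $f(1)=0$, then $f/(x-1)\in\E$. In other words, $\EE\cong\E/(x-1)\E$.
\end{thm}

The ring $S$ is differentially simple. Indeed, the $x^a$ are eigenvectors of $\delta$ with distinct eigenvalues, so a non-zero differential ideal contains one of these units. Hence the theory of \cite{Mau} applies, with the iterative derivation $\delta^n/n!$. A {\bf differential module} is a finitely generated $S$-module with a derivation compatible with $\delta$. By a {\bf PV-ring} we mean a ring
$$R=S[Y,\det(Y)^{-1}],\qquad Y\in\GL_n(\Omega),\quad \delta(Y)Y^{-1}\in\Mat_n(S).$$
These are Picard-Vessiot rings over $S$ by \cite[Prop.~5.3]{Mau}. Two PV-rings generate a PV-ring, as one sees from block diagonal matrices.

\begin{thm}[Maurischat, {\cite[Thm.~4.3, Cor.~5.5, Sect.~6]{Mau}}]\label{thm:pv}\
\begin{enumerate}
\item[(a)] Every differential module is a projective $S$-module.
\item[(b)] A PV-ring $R$ is faithfully flat over $S$ and is a union of differential modules.
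\item[(c)] The differential automorphisms of $R/S$ form an algebraic group $G=\Gal(R/S)$. The scheme $\Spec(R)$ is a $G$-torsor over $S$, and $R^G=S$.
\item[(d)] For PV-rings $R\subseteq R'$, restriction defines a surjective homomorphism $\Gal(R'/S)\to\Gal(R/S)$.
\end{enumerate}
\end{thm}

We also use Rosenlicht's theorem \cite{Ros}: for a connected group $G$, the units of $k[G]$ are the non-zero scalar multiples of characters.

\section{Picard-Vessiot rings and units}

We start with the fibre of $\R$ at $\m$ and with equations of order one.

\begin{lem}\label{lem:fibre}
The assignments $f\mapsto f(1)$ for $f\in\E$, $x^a\mapsto1$ and $\ell\mapsto\ell$ define an isomorphism from $\R/\m\R$ onto the polynomial ring $\EE[\ell]$.
\end{lem}

\begin{proof}
The elements $x^a\ell^j$ with $0\le a<1$ and $j\ge0$ form a basis of $S[\ell]$ over $k[x,x^{-1}]$, and they are linearly independent over $k((x))$. Therefore $\R\cong\E\otimes_{k[x]}S[\ell]$, and $\R/\m\R\cong(\E/(x-1)\E)[\ell]$. Now apply Theorem~\ref{thm:beukers}.
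\end{proof}

\begin{lem}\label{lem:order-one}
If $0\ne u\in\R$ and $\delta u\in Su$, then $u=\alpha x^ae^{\beta x}$ with $\alpha\in k^\times$, $a\in\QQ$ and $\beta\in k$.
\end{lem}

\begin{proof}
The element $\partial_\ell u$ satisfies the same equation as $u$, so it is a constant multiple of $u$. Its degree in $\ell$ is smaller, hence it is zero. For a suitable $z=x^{1/m}$ we thus have $\delta u/u\in k[z,z^{-1}]$ and $u=\alpha x^au_0$, where $u_0\in\E[z]$ has constant term $1$. Then $\delta u_0/u_0\in zk[z]$, and so $u_0=e^{q(z)}$ with $q\in zk[z]$. As an entire function of $z$, $u_0$ has order at most $m$, whence $\deg q\le m$. After multiplying by some $e^{\beta x}$ we may assume $\deg q<m$.

Write $e^{q(z)}=\sum_{j<m}z^jf_j(x)$ with $f_j\in\E$. Each $z^jf_j(z^m)$ is a linear combination of the functions $e^{q(\zeta z)}$ with $\zeta^m=1$. Hence $f_j$ has order less than $1$. But an $E$-function $\sum a_nx^n/n!$ which is not a polynomial has order $1$, since taking norms shows $|a_n|\ge c^{-n-1}$ whenever $a_n\ne0$, for some $c>0$. So all $f_j$ are polynomials, and $q=0$.
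\end{proof}

\begin{lem}\label{lem:union}
The ring $\R$ is the union of an increasing sequence of PV-rings.
\end{lem}

\begin{proof}
Let $f\in\E$, and let $y_1,\dots,y_n\in\R$ be a basis of solutions as in Theorem~\ref{thm:andre}. The Wronskian matrix $Y=(\delta^{i-1}y_j)$ satisfies $\delta(Y)Y^{-1}\in\Mat_n(S)$. By Lemma~\ref{lem:order-one}, $\det(Y)$ is a unit of $\R$. So $S[Y,\det(Y)^{-1}]$ is a PV-ring inside $\R$, and it contains $f$. Also $S[\ell]$ is a PV-ring, given by the matrix $\left(\begin{smallmatrix}1&\ell\\0&1\end{smallmatrix}\right)$. The claim follows because $\E$ is countable.
\end{proof}

The next proposition is the place where it matters that the base is a differentially simple ring and not a field.

\begin{prop}\label{prop:torsor}
Let $R\subseteq\R$ be a PV-ring and $G=\Gal(R/S)$. Then:
\begin{enumerate}
\item[(a)] The map $R/\m R\to\EE[\ell]$ is injective, and $G$ is connected.
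\item[(b)] There is $Y\in G(R)$ with $g(Y)=Yg$ for all $g\in G$, such that $\varphi\mapsto\varphi(Y)$ defines an isomorphism $S\otimes k[G]\to R$. One has $\delta(Y)Y^{-1}\in S\otimes\Lie(G)$.
\item[(c)] For every character $\chi$ of $G$ one has $\chi(Y)=\alpha x^ae^{\beta x}$ as in Lemma~\ref{lem:order-one}. Every $r\in R$ with $g(r)=\chi(g)r$ for all $g\in G$ lies in $Se^{\beta x}$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{(a)} By Lemma~\ref{lem:union} and Theorem~\ref{thm:pv}(b), the quotient $\R/R$ is a directed union of differential modules. These are projective, so $\R/R$ is flat over $S$. Hence $R\to\R$ stays injective modulo $\m$. The fibre $\Spec(R/\m R)$ is a $G$-torsor over the algebraically closed field $k$, so $R/\m R\cong k[G]$. As a subring of $\EE[\ell]$, this ring is an integral domain. Thus $G$ is connected.

\textbf{(b)} The first assertion says that the torsor $\Spec(R)$ is trivial. It is obtained by base change from a torsor $X$ over $k[z,z^{-1}]$, for some $z=x^{1/m}$. Torsors under connected groups over $k(z)$ are trivial by Steinberg's theorem \cite[Thm.~1.9]{Ste}. Let $B$ be a Borel subgroup. Since $X/B$ is proper over the curve $\Spec k[z,z^{-1}]$, a generic section of $X/B$ extends to a section. So $X$ comes from a $B$-torsor. The latter is trivial, because $B$ is an iterated extension of groups $\Gm$ and $\Ga$, and $k[z,z^{-1}]$ is a principal ideal domain. Finally, $\delta(Y)Y^{-1}\in R\otimes\Lie(G)$ is fixed by the action of $G$ on $R$, and $R^G=S$.

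\textbf{(c)} The unit $u=\chi(Y)$ satisfies $g(u)=\chi(g)u$. Hence $\delta u/u$ and $r/u$ lie in $R^G=S$, and Lemma~\ref{lem:order-one} applies.
\end{proof}

\begin{thm}\label{thm:units}
The units of $\EE$ are exactly the numbers $\alpha e^\beta$ with $\alpha\in k^\times$ and $\beta\in k$.
\end{thm}

\begin{proof}
These numbers are clearly units. Conversely, let $\xi\in\EE^\times$. By Lemmas \ref{lem:fibre} and \ref{lem:union}, there is a PV-ring $R\subseteq\R$ whose image in $\EE[\ell]$ contains $\xi$ and $\xi^{-1}$. By Proposition~\ref{prop:torsor}(a) and (b), the map $\varphi\mapsto\varphi(Y)\bmod\m\R$ is an isomorphism from $k[G]$ onto this image, and $G$ is connected. By Rosenlicht's theorem, $\xi$ is a scalar multiple of the image of $\chi(Y)$ for some character $\chi$. This image is of the form $\alpha e^\beta$ by Proposition~\ref{prop:torsor}(c).
\end{proof}

The theorem describes the points of the curve $XY=1$ with coordinates in $\EE$. It extends to all curves.

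\begin{cor}\label{cor:curves}
Let $\xi_1,\dots,\xi_r\in\EE$ generate a field of transcendence degree one over $k$. Then all $\xi_i$ lie in $k[\eta]$ for a single $\eta\in\EE$, or all $\xi_i$ lie in $k[e^\beta,e^{-\beta}]$ for a single $\beta\in k$.
\end{cor}

\begin{proof}
As above, the $\xi_i$ lie in a subring $k[G]$ of $\EE[\ell]$ with $G$ connected. This ring is normal. So the normalisation $B$ of $k[\xi_1,\dots,\xi_r]$ is contained in $k[G]\cap\Quot(\EE)\subseteq\EE$. The variety $G$ is rational, hence by L\"uroth's theorem $\Spec(B)$ is a smooth affine rational curve. This means $B=k[\eta,(\eta-\alpha_1)^{-1},\dots,(\eta-\alpha_s)^{-1}]$ with distinct $\alpha_j\in k$. By Theorem~\ref{thm:units}, each $\eta-\alpha_j$ has the form $\alpha e^\beta$, and $\beta\ne0$ since $\eta$ is transcendental. The Lindemann-Weierstrass theorem now forces $s\le1$.
\end{proof}

\begin{rem}
Siegel's original definition of $E$-functions has the bounds $O(n!^\varepsilon)$, for every $\varepsilon>0$, in place of $c^{n+1}$. Theorems \ref{thm:andre} and \ref{thm:beukers} hold for this class by \cite{Lep}, and its non-polynomial members still have order $1$. So the results of this section also hold for Siegel's class, with the same proofs. In the remaining sections we use only the definition of Section 2.
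\end{rem}

\section{Denominators and generic radii of convergence}

Throughout the section, let $z=x^{1/m}$ and $\vartheta=z\,d/dz=m\delta$, and let $K$ be a number field. The letter $v$ denotes a finite place of $K$, and $p$ its residue characteristic, with $|p|_v=1/p$. We put
$$\rho_v:=p^{-1/(m(p-1))}\qquad\text{and}\qquad\Bigl\|\sum c_iz^i\Bigr\|_v:=\max_i|c_i|_v\,\rho_v^i$$
for Laurent polynomials. The norm of a matrix is the maximum of the norms of its entries. For $0\le i\le N$ and $N\ge1$, Legendre's formula gives
\begin{equation}\label{eq:legendre}
\rho_v^i\le\bigl|\lfloor i/m\rfloor!\bigr|_v\le2pN\rho_v^i.
\end{equation}

For a series $f=\sum f_iz^i$ with coefficients in $K$ or in $\Mat_n(K)$, let $M_v(f,N)$ be the maximum of $1$ and the numbers $|\lfloor i/m\rfloor!\,f_i|_v$ for $i\le N$. By the decomposition \eqref{eq:Ez}, a series $f\in K[[z]]$ belongs to $\E[z]$ if and only if it satisfies a non-zero linear differential equation over $K(z)$ and the following two conditions.
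\begin{enumerate}
\item[(G)] For every embedding $K\to\CC$, $f$ is entire and $|f(z)|\le ce^{c|z|^m}$ for some $c$.
\item[(D)] $\sum_v\log M_v(f,N)=O(N)$.
\end{enumerate}
The series satisfying (D) form a ring, as $\lfloor i/m\rfloor!\,\lfloor j/m\rfloor!$ divides $\lfloor(i+j)/m\rfloor!$.

Let $A\in\Mat_n(K[z])$. On $\Mat_n(K[z,z^{-1}])$ we consider the operator $\nabla(W)=\vartheta W+WA$, and we put
$$B_s:=\binom{\nabla}{s}(1)\in\Mat_n(K[z]),\qquad b_{s,v}:=\max_{0\le j\le s}\|B_j\|_v\ge1.$$
Thus $\frac{z^s}{s!}\frac{d^sY}{dz^s}=B_sY$ for every solution of $\vartheta Y=AY$, and $\deg B_s\le s\deg A$.

Let $t$ be an element of a complete algebraically closed extension $L$ of $K_v$ such that $|f(t)|=\|f\|_v$ for all $f\in K[z]$. In the variable $y$ given by $z=t(1+y)$, the {\bf generic solution}
$$U(y):=\sum_{s\ge0}B_s(t)y^s$$
is the solution of $\vartheta U=AU$ with $U(0)=1$.

\begin{lem}\label{lem:lambda}
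The limit $\lambda_v(A):=\lim_{s\to\infty}\frac1s\log b_{s,v}$ exists and is finite, and $e^{-\lambda_v(A)}$ is the minimum of $1$ and the radius of convergence of $U$. Furthermore:
\begin{enumerate}
\item[(a)] $\lambda_v(\vartheta(P)P^{-1}+PAP^{-1})=\lambda_v(A)$ for $P\in\GL_n(K[z,z^{-1}])$, whenever the new matrix is again polynomial.
\item[(b)] If $\|A^{(j)}-A\|_v\to0$, then $\limsup_j\lambda_v(A^{(j)})\le\lambda_v(A)$.
\item[(c)] If $\|A\|_v\le1$, then $b_{s,v}\le s^{n-1}e^{s\lambda_v(A)}$ for all $s\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\nu_s$ be the operator norm of $\nabla(\nabla-1)\cdots(\nabla-s+1)=z^s(z^{-1}\nabla)^s$. Multiplication by $z$ scales all norms by $\rho_v$, so $\nu_{s+s'}\le\nu_s\nu_{s'}$. Hence $\nu_s^{1/s}$ converges to $\nu:=\inf_{s\geq1}\nu_s^{1/s}$. The Leibniz rule reads
$$\binom\nabla s(W)=\sum_{j=0}^s\binom{\vartheta}{s-j}(W)\,B_j,$$
and the operators $\binom\vartheta j$ have norm at most $1$. Therefore $\|B_s\|_v\le\nu_s/|s!|_v\le b_{s,v}$, and so $b_{s,v}=\max_{j\le s}\nu_j/|j!|_v$. It follows that the limit exists, and that
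$$\lambda_v(A)=\log\max\{1,\ p^{1/(p-1)}\nu\}.$$
The statement on $U$ follows from $|B_s(t)|=\|B_s\|_v$.

In (a), the map $W\mapsto WP$ is bounded, has a bounded inverse, and intertwines the two operators $\nabla$. So $\nu$ is unchanged. For (b), each $\nu_s$ depends continuously on $A$, and an infimum of continuous functions is upper semicontinuous. Finally, the theorem of Dwork and Robba (\cite{DR}, see also \cite[Ch.~IV, \S3]{DGS}) states that if $U$ converges for $|y|<r$, where $r\le1$, then
$$\|B_s\|_v\,r^s\le s^{n-1}\max_{0\le j<n}\|j!\,B_j\|_v\,r^j\qquad(s\ge1).$$
If $\|A\|_v\le1$, then $\|j!\,B_j\|_v\le1$ for all $j$. This gives (c).
\end{proof}

\begin{defn}
We call $A=\sum A_jz^j\in\Mat_n(K[z])$ {\bf admissible} if its trace is zero, the eigenvalues of $\Gamma:=A_0$ are rational, and no two of them differ by a non-zero integer. In this case the equation $\vartheta F=AF-F\Gamma$ has a unique solution $F=\sum_{i\ge0}F_iz^i$ with $F_0=1$, determined by
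\begin{equation}\label{eq:recursion}
(i-\ad\Gamma)F_i=\sum_{j=1}^iA_jF_{i-j}.
\end{equation}
We call $F$ the {\bf normalised solution} of $A$. Its determinant is $1$, and its entries satisfy linear differential equations over $K(z)$.
\end{defn}

\begin{rem}\label{rem:in-group}
Let $H\subseteq\SL_n$ be a closed subgroup, and assume that the coefficients of $A$ lie in $\Lie(H)$. If $A$ is admissible, then $F\in H(k[[z]])$. Indeed, $i-\ad\Gamma$ is invertible on $\Lie(H)$ for $i\ge1$. So the terms of positive degree in $A$ can be removed one after the other by gauge transformations $\exp(z^iX_i)$ with $X_i\in\Lie(H)$, and $F$ is their infinite product. The same argument at the ordinary point $y=0$ shows $U\in H(L[[y]])$, for any $K$-embedding $k\to L$.
\end{rem}

\begin{prop}\label{prop:criterion}
Let $A$ be admissible with normalised solution $F$. Then $F$ satisfies {\rm(D)} if and only if $\sum_v\lambda_v(A)<\infty$.
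\end{prop}

\begin{proof}
Since $\det F=1$, the matrix $F$ satisfies (D) if and only if $F^{-1}$ does. From $\nabla(W)F=\vartheta(WF)+WF\Gamma$ we obtain, for every polynomial $Q$ over $K$,
\begin{equation}\label{eq:key}
Q(\nabla)(1)\cdot F=\sum_{i\ge0}F_i\,Q(\Gamma+i)\,z^i.
\end{equation}
Fix a matrix in $\GL_n(K)$ which transforms $\Gamma$ into Jordan form. Call $v$ \emph{good} if this matrix, its inverse and all $A_j$ are $v$-integral. Almost all places are good, and the eigenvalues of $\Gamma$ are integral at good places. Fix an integer $D\ge\max\{1,\deg A\}$ such that, for all eigenvalues $a,b$ of $\Gamma$ and all $i\ge1$, the numerator of the non-zero rational number $b-a-i$ has absolute value at most $Di$.

\smallskip

Assume first that $F$ satisfies (D). Let $v$ be good and $s\geq 1$. On a Jordan block, $\Gamma+i$ has the form $c+J$ with $c\in\ZZ_p$, $J$ integral and $J^n=0$. The identities
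$$\binom{c+J}{j}=\sum_{l=0}^j\binom{c}{j-l}\binom Jl,\qquad\binom Jl=\pm\frac Jl\prod_{0<l'<l}\Bigl(1-\frac J{l'}\Bigr)\quad(l\ge1)$$
show that $\bigl|\binom{\Gamma+i}{j}\bigr|_v\le s^{n-1}$ for $j\le s$. We apply \eqref{eq:key} to $Q(X)=\binom Xj$ and multiply by $F^{-1}$. As $\deg B_j\le Ds$, the first inequality in \eqref{eq:legendre} yields
$$b_{s,v}\le s^{n-1}M_v(F,Ds)\,M_v(F^{-1},Ds).$$
Sum the logarithms over a finite set of good places, divide by $s$, and let $s\to\infty$. By (D), the sum of the $\lambda_v(A)$ over this set is bounded independently of the set. Hence $\sum_v\lambda_v(A)<\infty$.

\smallskip

Now assume $\sum_v\lambda_v(A)<\infty$, and let $N\ge2$. We first note that
\begin{equation}\label{eq:count}
\prod_{i=1}^N|b-a-i|_v^{-1}\le DN\,|N!|_v^{-1}
\end{equation}
for eigenvalues $a,b$ with $b-a\in\ZZ_p$. Indeed, $p^l$ divides at most $\lfloor N/p^l\rfloor+1$ of the numbers $b-a-i$, and none of them if $p^l>DN$. We estimate $M_v(F^{-1},N)$ in three cases.

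\textbf{Case 1:} $v$ is good and $p>DN$. For $1\le i\le N$, the determinant of $i-\ad\Gamma$ is a $v$-adic unit. By \eqref{eq:recursion}, $F$ is $v$-integral modulo $z^{N+1}$. So $M_v(F^{-1},N)=1$.

\textbf{Case 2:} $v$ is not good. By \eqref{eq:recursion} and Cramer's rule there is a constant $c\geq1$ with
$$\max_{i\le N}|F_i|_v\le c^N\prod_{a,b}\prod_{i=1}^N\max\{1,|b-a-i|_v^{-1}\},$$
where $a$ and $b$ run over the eigenvalues with multiplicities. Pairs with $b-a\notin\ZZ_p$ contribute $1$. By \eqref{eq:count} the right hand side is $e^{O(N)}$, and therefore $\log M_v(F^{-1},N)=O(N)$. There are only finitely many such $v$.

\textbf{Case 3:} $v$ is good and $p\le DN$. Consider
$$Q(X):=\prod_a\frac{(X-a-1)\cdots(X-a-N)}{N!},$$
where $a$ runs over the eigenvalues with multiplicities. By the Cayley-Hamilton theorem, $Q(\Gamma+i)=0$ for $1\le i\le N$. By admissibility, $Q(\Gamma)$ is invertible. So \eqref{eq:key} gives
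$$F^{-1}\equiv Q(\Gamma)^{-1}\cdot Q(\nabla)(1)\mod z^{N+1}.$$
The polynomial $Q$ maps $\ZZ$ into $\ZZ_p$, hence it is a $\ZZ_p$-linear combination of the $\binom Xs$ with $s\le nN$. By Lemma~\ref{lem:lambda}(c),
$$\|Q(\nabla)(1)\|_v\le(nN)^{n-1}e^{nN\lambda_v(A)}.$$
On a Jordan block $b+J$, the matrix $Q(\Gamma)^{-1}$ is the product over $a$ of the matrices
$$\frac{N!}{\prod_{i=1}^N(b-a-i)}\cdot\prod_{i=1}^N\Bigl(1+\frac{J}{b-a-i}\Bigr)^{-1}.$$
The first factor has norm at most $DN$ by \eqref{eq:count}. The second has norm at most $(DN)^{n-1}$, as $J^n=0$. Together with \eqref{eq:legendre} we get
$$M_v(F^{-1},N)\le2pN\,(DN)^{n^2}(nN)^{n-1}e^{nN\lambda_v(A)}.$$
Thus $\log M_v(F^{-1},N)\le O(\log N)+nN\lambda_v(A)$, uniformly in $v$. There are $O(N/\log N)$ places in this case, so their total contribution is $O(N)$.

Hence $F^{-1}$ satisfies (D).
\end{proof}

\begin{lem}\label{lem:isogeny}
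Let $H\subseteq\SL_n$ and $\tilde H\subseteq\SL_{\tilde n}$ be semisimple groups, and let $\tilde H\to H$ be an isogeny. Let $\tilde A\in\Mat_{\tilde n}(K[z])$ have coefficients in $\Lie(\tilde H)$, with image $A\in\Mat_n(K[z])$. If $p$ does not divide the degree of the isogeny, then $\lambda_v(\tilde A)\le\lambda_v(A)$.
\end{lem}

\begin{proof}
The generic solution $\tilde U\in\tilde H(L[[y]])$ maps to the generic solution $U\in H(L[[y]])$, by uniqueness of the latter. Let $r\in|L^\times|$ with $r<e^{-\lambda_v(A)}$, and let $\mathcal O$ be the ring of power series over $L$ which converge for $|y|\le r$. Then $U\in H(\mathcal O)$. The lifts of $U$ form a torsor over $\mathcal O$ under the kernel of the isogeny, which is a product of groups $\mu_d$ with $p\nmid d$. The ring $\mathcal O$ is a principal ideal domain. Its units have the form $c(1+f)$ with $c\in L^\times$ and $f$ of supremum norm less than $1$, so they are $d$-th powers. By Kummer theory the torsor is trivial, i.e.~$U$ has a lift in $\tilde H(\mathcal O)$. This lift differs from $\tilde U$ by a constant element of the kernel. Hence $\tilde U$ converges for $|y|\le r$.
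\end{proof}

\section{The Galois groups}

We now show that the groups $\Gal(R/S)$ for $R\subseteq\R$ are large in three respects. We begin with covers of semisimple quotients.

\begin{thm}\label{thm:lifting}
Let $R\subseteq\R$ be a PV-ring, $\pi:\Gal(R/S)\to H$ a homomorphism onto a semisimple group, and $\tilde H\to H$ the simply connected cover. Then there is a PV-ring $R'$ with $R\subseteq R'\subseteq\R$ such that the composite $\Gal(R'/S)\to H$ lifts to a homomorphism $\Gal(R'/S)\to\tilde H$.
\end{thm}

\begin{proof}
Embed $H$ and $\tilde H$ into special linear groups, and identify their Lie algebras with $\fh$. Applying $\pi$ to the point of Proposition~\ref{prop:torsor}(b), we obtain $Y\in H(R)$ with $g(Y)=Y\pi(g)$. Choose $z=x^{1/m}$ such that $Y$ has entries in $\E[z,z^{-1}][\ell]$ and $A:=\vartheta(Y)Y^{-1}$ lies in $\fh[z,z^{-1}]$. These properties are preserved if $Y$ is multiplied from the left by an element of $H(k[z,z^{-1}])$.

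\textbf{Step 1:} We make $A$ admissible.\\
The matrix $\partial_\ell Y$ satisfies the same equation as $Y$. So $X:=Y^{-1}\partial_\ell Y$ is a constant element of $\fh$. As $Y$ is a polynomial in $\ell$, $X$ is nilpotent and
$$Y=F\exp(\ell X)\qquad\text{with }F\in H(\E[z,z^{-1}]).$$
By the Iwasawa decomposition, $F=u\,\eta(z)\,\kappa$, where $u$ is a $k((z))$-point of the unipotent radical of a Borel subgroup, $\eta$ is a cocharacter, and $\kappa\in H(k[[z]])$. The unipotent radical is an affine space, so $u$ can be approximated $z$-adically by points $u'$ over $k[z,z^{-1}]$. For a close enough approximation, $\eta(z)^{-1}u'^{-1}F\in H(k[[z]])$. Hence we may assume $F\in H(k[[z]])$, and then also $F(0)=1$.

Now $F$ has entries in $\E[z]$ by \eqref{eq:Ez}. The matrix $A=\vartheta(F)F^{-1}+F(mX)F^{-1}$ has no pole at $0$, so $A\in\fh[z]$, and $A(0)=mX$ is nilpotent. Therefore $A$ is admissible with normalised solution $F$.

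\textbf{Step 2:} We lift $F$ to $\tilde H(\E[z])$.\\
Let $\tilde A$ be the matrix of $A$ in the representation of $\tilde H$. It is admissible, too. Its normalised solution $\tilde F$ lies in $\tilde H(k[[z]])$ by Remark~\ref{rem:in-group}, and it maps to $F$ by uniqueness. Let $K$ be a number field over which all these data are defined. By Proposition~\ref{prop:criterion}, $\sum_v\lambda_v(A)<\infty$. By Lemma~\ref{lem:isogeny} and the finiteness of each single $\lambda_v(\tilde A)$, also $\sum_v\lambda_v(\tilde A)<\infty$. So $\tilde F$ satisfies (D), again by Proposition~\ref{prop:criterion}.

Under every embedding $K\to\CC$ the series $\tilde F$ is entire, since it solves a linear system whose only finite singularity is a simple pole at $0$. As $\tilde H\to H$ is finite, the entries of $\tilde F$ satisfy monic equations whose coefficients are polynomials over $K$ in the entries of $F$. So they inherit the bound (G). Hence $\tilde F\in\tilde H(\E[z])$.

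\textbf{Step 3:} We construct $R'$.\\
The point $\tilde Y:=\tilde F\exp(\ell X)\in\tilde H(\R)$ maps to $Y$ and satisfies $\vartheta\tilde Y=\tilde A\tilde Y$. So $R':=R[\tilde Y]$ is a PV-ring inside $\R$, and $g\mapsto\tilde Y^{-1}g(\tilde Y)$ is the required lift.
\end{proof}

The equations used in the next proof are, up to gauge transformations, pull-backs of generalised Frenkel-Gross connections \cite{FG}, whose Galois groups are studied in \cite{KS}. We have to show that they are solved by $E$-functions. For this we use affine Weyl group symmetries of the kind known from Painlev\'e equations \cite{NY}. We also include a direct computation of the group, in the spirit of \cite{MS}.

\begin{thm}\label{thm:existence}
Every semisimple group $H$ of adjoint type is the Galois group of a PV-ring $R\subseteq\R$.
\end{thm}

\begin{proof}
Let $\fh=\Lie(H)$, and embed $H$ into $\SL(\fh)$. Fix a Cartan subalgebra $\ft$ and a Chevalley basis, which gives a $\QQ$-structure. Let $(\alpha_i)_{i\in I}$ consist of the simple roots together with the lowest root of each simple factor, and let $(e_i,h_i,f_i)$ be corresponding $\mathfrak{sl}_2$-triples over $\QQ$. Then $[e_i,f_j]=0$ for $i\ne j$, and the $e_i$ generate $\fh$. By Kostant \cite[\S6]{Kos}, the element
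$$\Lambda:=\sum_{i\in I}e_i$$
is semisimple.

We will need that $\ft\subseteq[\Lambda,\fh]$. To see this, we may assume that $\fh$ is simple with Coxeter number $h$. Let $c$ be the element of the torus on which all $\alpha_i$ take the value $e^{2\pi\sqrt{-1}/h}$. It multiplies $\Lambda$ by a scalar, and its fixed space in $\fh$ is $\ft$. No non-zero element of $\ft$ commutes with $\Lambda$. So $c$ has no non-zero fixed vector in $\Ker(\ad\Lambda)\cong\fh/[\Lambda,\fh]$, and the image of $\ft$ in this quotient is zero.

Choose $\mu\in\ft_\QQ$ such that
\begin{equation}\label{eq:generic}
\omega(\mu)\notin\ZZ\quad\text{for every non-zero weight $\omega$ of $\fh\otimes\fh$ or of $\textstyle\bigwedge^\bullet\fh$.}
\end{equation}
Any sufficiently small $\mu$ outside finitely many hyperplanes will do. Then $A:=\mu+x\Lambda$ is admissible, with $m=1$ and $K=\QQ$. Let $F\in H(\QQ[[x]])$ be its normalised solution.

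\textbf{Step 1:} The entries of $F$ are $E$-functions.\\
By \eqref{eq:recursion}, the archimedean norm of $i!\,F_i$ grows at most exponentially, which gives (G). By Proposition~\ref{prop:criterion}, it remains to show $\lambda_p(A)=0$ for almost all primes $p$.

For $\mu'\in\ft_\QQ$ and $\gamma\in\QQ$, the gauge transformation $\exp(\gamma f_i/x)$ takes $\mu'+x\Lambda$ to
$$\mu'-\gamma h_i+x\Lambda+\gamma\,(\alpha_i(\mu')-1-\gamma)\,f_i/x.$$
For $\gamma=\alpha_i(\mu')-1$ this equals $s_i(\mu')+x\Lambda$, where $s_i$ is the reflection in the hyperplane $\alpha_i=1$. On a simple factor with Coxeter number $h$, these hyperplanes are the images of the walls of the fundamental alcove under $y\mapsto\rho^\vee-hy$, where $\rho^\vee$ is half the sum of the positive coroots. So the group generated by the $s_i$ contains the translations by $h$ times the coroot lattice of that factor. Altogether it contains the translations by a lattice $\Xi$ of full rank in $\ft_\QQ$. Lemma~\ref{lem:lambda}(a) gives
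$$\lambda_p(A)=\lambda_p(\mu'+x\Lambda)\qquad\text{for all }\mu'\in\mu+\Xi.$$
For almost all $p$ we have $\mu\in\ZZ_p\otimes_\ZZ\Xi$, so that $0$ is a $p$-adic limit of such elements $\mu'$. Then $\lambda_p(A)\le\lambda_p(x\Lambda)$ by Lemma~\ref{lem:lambda}(b). For the matrix $x\Lambda$ one has $B_s=x^s\Lambda^s/s!$. Hence $\lambda_p(x\Lambda)=0$ by \eqref{eq:legendre}, as soon as $\Lambda$ is $p$-integral.

\textbf{Step 2:} We construct a line which is stable under the Galois group.\\
By Step 1, $Y:=Fx^\mu$ lies in $H(\R)$, and $\delta Y=AY$. Let $R=S[Y]$. The group $G=\Gal(R/S)$ is connected, and $g\mapsto Y^{-1}g(Y)$ embeds it into $H$. Let $\sigma$ be the differential automorphism of $\Omega$ which fixes $k((x))(\ell)$ and multiplies $x^a$ by $e^{2\pi\sqrt{-1}a}$. Then $\sigma(S)=S$ and $\sigma(Y)=Y\tau$, where $\tau=\exp(2\pi\sqrt{-1}\mu)\in H$. So $\sigma$ preserves $R$, and conjugation by $\sigma$ shows that $\tau$ normalises $G$.

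By \eqref{eq:generic}, the eigenspaces of $\tau$ in $\fh$ are $\ft$ and the root spaces. Hence $\Lie(G)$ is the sum of a subspace of $\ft$ and of some root spaces. So $\fq:=\Lie(G)+\ft$ is a subalgebra, and it is stable under $G$. Let $w\in\bigwedge^{\dim\fq}\fh$ span the top exterior power of $\fq$. It is an eigenvector for $G$, and a weight vector for $\ft$ of some weight $\omega$.

\textbf{Step 3:} $G=H$.\\
By Proposition~\ref{prop:torsor}(c), there is $\beta\in k$ such that all coordinates of $Yw=x^{\omega(\mu)}Fw$ lie in $Se^{\beta x}$. So the coordinates of $q:=e^{-\beta x}Fw$ lie in $S\cap k[[x]]=k[x]$. Write $q=q_0+\dots+q_dx^d$ with $q_0=w$ and $q_d\ne0$, and put $q_{-1}=0$. The differential equation becomes
$$\delta q+(\omega(\mu)-\mu)q=x(\Lambda-\beta)q.$$
Comparing the coefficients of $x^{d+1}$ and $x^d$, we find
$$(\Lambda-\beta)q_d=0,\qquad(d+\omega(\mu)-\mu)q_d=(\Lambda-\beta)q_{d-1}.$$
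Write $\mu=[\Lambda,Z]$ with $Z\in\fh$. Then $\mu q_d=(\Lambda-\beta)Zq_d$. Hence $(d+\omega(\mu))q_d$ lies both in the kernel and in the image of the semisimple operator $\Lambda-\beta$, and so $d+\omega(\mu)=0$. By \eqref{eq:generic} this forces $\omega=0$ and $d=0$.

Thus $\Lambda w=\beta w$, which means that $\Lambda$ normalises $\fq$. In particular $[\ft,\Lambda]\subseteq\fq$. As $\fq$ is stable under $\ft$, it contains all $e_i$, and therefore $\fq=\fh$. So $\Lie(G)$ contains all root spaces, and $G=H$.
\end{proof}

\begin{prop}\label{prop:unipotent}
For every $r\geq1$, there is a PV-ring $R\subseteq\R$ with Galois group $\Ga^r\rtimes\Gm$.
\end{prop}

\begin{proof}
Take distinct rational numbers $a_1,\dots,a_r$ strictly between $0$ and $1$. The classical series $y_j=\sum_{n\geq0}x^{n+a_j}/(n!\,(n+a_j))$ lie in $\R$ and satisfy $\delta y_j=x^{a_j}e^x$. Let $y$ be the column of the $y_j$. The matrix $\left(\begin{smallmatrix}1_r&y\\0&e^x\end{smallmatrix}\right)$ defines a PV-ring whose group $G\subseteq\Ga^r\rtimes\Gm$ maps onto $\Gm$, since $e^x\notin S$. Adding constants to the $y_j$ conjugates $G$. By conjugacy of maximal tori, we may thus assume $G=V\rtimes\Gm$ for a subspace $V\subseteq k^r$.

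Suppose $V\ne k^r$. Then $s=e^{-x}\sum\gamma_jy_j$ is $G$-invariant for some $\gamma_j\in k$, not all zero. So $s\in S$ and $\delta s+xs=\sum\gamma_jx^{a_j}$. Choose $j$ with $\gamma_j\ne0$, and let $s_j$ be the part of $s$ with exponents in $a_j+\ZZ$. Then $\delta s_j+xs_j=\gamma_jx^{a_j}$. But the lowest term of $\delta s_j$ and the highest term of $xs_j$ are two different non-zero terms of the left hand side. This is a contradiction.
\end{proof}

\section{The structure of the ring of values}

As in the introduction, let $H_1,H_2,\dots$ be a sequence of simply connected almost simple groups in which every isomorphism class occurs infinitely often.

\begin{thm}\label{thm:structure}
There is a $k$-subalgebra $\PP$ of $\EE$ such that
$$\EE=\bigoplus_{\beta\in k}\PP\,e^\beta\qquad\text{and}\qquad\PP\cong k[t_1,t_2,\dots]\otimes\bigotimes_{j\ge1}k[H_j].$$
\end{thm}

\begin{proof}
Write $\R$ as the union of PV-rings $R_1\subseteq R_2\subseteq\cdots$ with $\ell\in R_1$. The groups $G_i=\Gal(R_i/S)$ are connected, and the maps $G_{i+1}\to G_i$ are surjective. Every PV-ring inside $\R$ is contained in some $R_i$.

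\textbf{Step 1:} We remove $\ell$.\\
The formula $g(\ell)=\ell+c(g)$ defines compatible homomorphisms $c:G_i\to\Ga$, which are surjective since $\ell\notin S$. The fibres $X_i=\Spec(R_i/\m R_i)$ are $G_i$-torsors over $k$, and the equivariant maps $X_{i+1}\to X_i$ are surjective. Choose a point of $X_1(k)$ at which $\ell$ vanishes, and lift it successively to all $X_i$. By Lemma~\ref{lem:fibre}, these points give an isomorphism $\EE[\ell]\cong\varinjlim k[G_i]$ under which $\ell$ corresponds to $c$. Hence
$$\EE\cong\varinjlim k[G_i'],\qquad G_i':=\Ker(c:G_i\to\Ga).$$

\textbf{Step 2:} We split off the unipotent part.\\
Surjections map Levi subgroups onto Levi subgroups, and Levi subgroups are conjugate. So we can choose Levi subgroups $L_i\subseteq G_i$ such that $L_{i+1}$ maps onto $L_i$. The map $c$ is trivial on $L_i$. Therefore $G_i'=U_i\rtimes L_i$, where $U_i$ is the kernel of $c$ on the unipotent radical of $G_i$, and $U_{i+1}$ maps onto $U_i$. This gives
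$$\EE\cong\varinjlim k[U_i]\otimes\varinjlim k[L_i].$$
Through the exponential maps, the first factor is the symmetric algebra of the vector space $\varinjlim\Lie(U_i)^*$. By Proposition~\ref{prop:unipotent}, this space has countably infinite dimension. So the first factor is isomorphic to $k[t_1,t_2,\dots]$.

\textbf{Step 3:} We split the reductive part.\\
Let $D_i$ be the derived group of $L_i$, let $T_i=L_i/D_i$, and let $\tilde D_i$ be the simply connected cover of $D_i$. It is also the simply connected cover of the adjoint group $L_i^{\rm ad}$, which is a quotient of $G_i$. By Theorem~\ref{thm:lifting}, for all sufficiently large $j$ the map $L_j\to L_i^{\rm ad}$ lifts to a homomorphism $\tau_{ij}:L_j\to\tilde D_i$.

Two homomorphisms from a connected group are equal if they agree after composition with an isogeny. This has two consequences. First, the $\tau_{ij}$ are compatible with the maps $L_{j+1}\to L_j$ and with the natural surjections $\tilde D_{i+1}\to\tilde D_i$. Second, the composite of $\tau_{ij}|_{D_j}$ with $\tilde D_i\to D_i$ is the transition map $D_j\to D_i$. In particular $\tau_{ij}(D_j)=\tilde D_i$. Hence the homomorphism $L_j\to T_j\times\tilde D_i$ is surjective, and its kernel maps trivially to $L_i$. In terms of coordinate rings,
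$$k[L_i]\subseteq k[T_j]\otimes k[\tilde D_i]\subseteq k[L_j].$$
Passing to the limit, we get
$$\varinjlim k[L_i]=\varinjlim k[T_i]\otimes\varinjlim k[\tilde D_i].$$

\textbf{Step 4:} We identify the last two factors.\\
The subring $\varinjlim k[T_i]$ of $\EE$ is spanned by the characters of the connected groups $G_i'$. By Rosenlicht's theorem, it is the $k$-span of $\EE^\times$. By Theorem~\ref{thm:units} and the Lindemann-Weierstrass theorem, this span is $\bigoplus_{\beta\in k}ke^\beta$.

Each $\tilde D_i$ is a product of simply connected almost simple groups, and the surjection $\tilde D_{i+1}\to\tilde D_i$ identifies $\tilde D_i$ with the product of some of the factors of $\tilde D_{i+1}$. By Theorem~\ref{thm:existence}, every semisimple group of adjoint type is a quotient of some $G_i$, and hence of $\tilde D_i$. So the number of factors of any given type tends to infinity, and $\varinjlim k[\tilde D_i]\cong\bigotimes_jk[H_j]$. The theorem follows with $\PP=\varinjlim k[U_i]\otimes\varinjlim k[\tilde D_i]$.
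\end{proof}

Fischler and Rivoal \cite{FR26} proved that an element of $\EE$ lying in the field $k(e^\beta\mid\beta\in k)$ is a $k$-linear combination of numbers $e^\beta$. The theorem strengthens this as follows.

\begin{cor}
The field $\Quot(\EE)$ is purely transcendental over $k(e^\beta\mid\beta\in k)$. Every element of $\EE$ which is algebraic over the latter field is a $k$-linear combination of numbers $e^\beta$.
\end{cor}

\begin{proof}
The first statement holds because the varieties $H_j$ are rational. So an element of $\EE$ which is algebraic over $k(e^\beta\mid\beta\in k)$ lies in this field. It then lies in the ring $\bigoplus ke^\beta$, since $\EE$ has a basis over this ring which contains~$1$.
\end{proof}

We end with factorisation. It was observed in \cite{FR26} that $e-1$ is a product of arbitrarily many non-units. Numbers of this kind turn out to be the only obstruction to unique factorisation.

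\begin{cor}\label{cor:ritt}
Any two non-zero elements of $\EE$ have a greatest common divisor. Every $0\ne\xi\in\EE$ can be written as
$$\xi=\alpha e^\beta\cdot\pi_1\cdots\pi_r\cdot\prod_{j=1}^s(e^{\beta_j}-\alpha_j),$$
with $r,s\geq0$, $\alpha,\alpha_j,\beta_j\in k^\times$, $\beta\in k$, and prime elements $\pi_i$ of $\EE$. The $\pi_i$ are unique up to order and units.
\end{cor}

\begin{proof}
Let $\PP_n=k[t_1,\dots,t_n]\otimes k[H_1\times\dots\times H_n]\subseteq\PP$. This ring is factorial, since a simply connected semisimple group has trivial Picard group \cite{FI}. For a finitely generated subgroup $M$ of $(k,+)$, put $B(n,M):=\bigoplus_{\beta\in M}\PP_ne^\beta$. This is a Laurent polynomial ring over $\PP_n$, hence factorial. The ring $\EE$ is the directed union of these rings, and the inclusions between them are faithfully flat. So non-units stay non-units, and coprime elements stay coprime. Hence greatest common divisors exist in $\EE$.

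For the existence of the factorisation, we may assume that $\xi$ is a prime element of some $B=B(n,M)$. Let $L=\Quot(B/\xi B)$. The group $W=L^\times/k^\times$ is free abelian, as it embeds into the group of divisors of a normal projective model of $L$. Consider the homomorphism $M\to W$, $\beta\mapsto e^\beta$.

If it is not injective, then $\xi$ divides some $e^\beta-\alpha$ with $0\ne\beta\in M$ and $\alpha\in k^\times$. The prime factors of this element in $B$ have the form $e^{\beta'}-\alpha'$ with $\beta'$ primitive in $M$. So $\xi$ is one of them up to a unit, and we are done.

If it is injective, consider the finite \'etale extensions $B_N=B(n,\frac1NM)$ of $B$. The number of prime factors of $\xi$ in $B_N$ is the number of fields into which $L\otimes_BB_N$ decomposes. By Kummer theory, this is the order of the kernel of $M/NM\to W/NW$. It is at most the order of the torsion subgroup of $W/M$, which is finite. Choose $N$ for which the number is maximal. Then the prime factors of $\xi$ in $B_N$ stay prime in $B_{N'}$ for all multiples $N'$ of $N$. Every ring $B(n',M')$ is contained in one of the form $B(n'',\frac1{N'}M\oplus M'')$ with $n''\geq n$, and the latter is the tensor product over $k$ of $B_{N'}$ with an integral domain. As $k$ is algebraically closed, the factors stay prime there. So they are prime in $\EE$.

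For uniqueness, it is enough to show that no prime element $\pi$ of $\EE$ divides a number $e^\beta-\alpha$ with $\alpha,\beta\in k^\times$. Otherwise, $\pi$ would be an irreducible divisor of $e^\beta-\alpha$ in some $B(n,M)$. Up to a unit it would then equal some
$$e^{\beta'}-\alpha'=(e^{\beta'/2}-\sqrt{\alpha'})(e^{\beta'/2}+\sqrt{\alpha'})$$
with $\alpha',\beta'\in k^\times$. This is a product of two non-units of $\EE$, a contradiction.
\end{proof}

\end{document}
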